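\documentclass[leqno]{amsart}
\usepackage{amsmath, amssymb, amsthm, enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\M}{{\mathcal M}}
\newcommand{\Ha}{{\mathcal H}}
\newcommand{\Hat}{{\mathcal H}^c_{\rm at}}
\newcommand{\BMO}{{\rm BMO}}
\newcommand{\real}{{\mathbb R}}
\newcommand{\f}{\varphi}
\newcommand{\e}{\varepsilon}
\newcommand{\8}{\infty}
\newcommand{\les}{\lesssim}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}

\begin{document}

\title[$\Ha_1$-BMO duality for Markov semigroups]{$\Ha_1$-BMO duality for arbitrary Markov semigroups and applications to harmonic analysis on free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the $\Ha_1$-BMO duality problem for the Poisson semigroup subordinated to an arbitrary symmetric Markov semigroup on a semifinite von Neumann algebra. The dual of the Hardy space defined by the Littlewood-Paley-Stein $g$-function is the semigroup BMO space. The constants are absolute, and no assumption is made on kernels, curvature or dilations. We also obtain an atomic decomposition, interpolation, a bounded holomorphic functional calculus and a characterization by general test functions. As an application, we identify a predual of the BMO space of a free group.
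\end{abstract}

\maketitle


\section{Introduction and main results}


Every Markov semigroup carries a Hardy space and a BMO space whose definitions involve no geometry. If $(P_t)$ is the subordinated Poisson semigroup, their norms are
 $$\Big\|\Big(\int_0^\8\big|t\,\partial_tP_tf\big|^2\,\frac{dt}t\Big)^{\frac12}\Big\|_1\quad\text{and}\quad \sup_{t>0}\big\|P_t|g-P_tg|^2\big\|_\8^{\frac12}.$$
The square function is that of Stein \cite{Stein}, carried over to von Neumann algebras by Junge, Le Merdy and Xu \cite{JLX}. The BMO norm was studied by Mei \cite{Mei08} and by Junge and Mei \cite{JM}, and it is a standard endpoint in noncommutative harmonic analysis. Our purpose is to prove that the second space is always the dual of the first.

For the classical Poisson semigroup this is Fefferman's theorem \cite{FS}. Versions for other operators are known on doubling metric spaces, under off-diagonal bounds on the semigroup (see \cite{DY, HLMMY}). In the noncommutative setting, the duality was proved for martingales by Pisier and Xu \cite{PX97} and for operator-valued functions on $\real^d$ by Mei \cite{Mei07}. The search for a duality depending on the semigroup alone is the subject of Mei's papers \cite{Mei08, Mei12}, which are the closest to ours. He obtained a duality inequality involving a larger square function of conic type. He obtained a full duality under further hypotheses: an $L_{1/2}$-estimate and a monotonicity or continuity condition on the semigroup, together with the curvature condition $\Gamma_2\ge0$ in \cite{Mei12}. As far as we know, the general case has remained open, even for commutative algebras.

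Our method comes from the work of Xia, Xiong and Xu \cite{XXX}, who characterize operator-valued Hardy spaces on $\real^d$ by radial square functions without using any maximal function of $f$. They pair $f$ with a BMO function through a reproducing formula, and apply the Cauchy-Schwarz inequality with a power of the truncated square function of $f$ as an operator weight. One factor telescopes. The other is controlled by a Carleson condition, once the weight has been dominated by an increasing family adapted to dyadic cubes. (Weights of this kind go back to the martingale proof of Fefferman's inequality; see \cite{Garsia, PX97, Mei07}.)

The domination step rests on cones and cubes, which a general semigroup does not provide. We replace it by building the adaptedness into the weight. The truncated square function is formed one scale at a time, and the semigroup is applied after each step:
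 $$W_k=P_{t_k}\big((W_{k-1}^2+D_k)^{\frac12}\big),$$
where $D_k$ is the contribution of the scale $t_k$. These weights are automatically compatible with Carleson measures. However, $P_t$ does not commute with square roots, so the trace of $W_k$ might be much larger than that of the square function. We exclude this by following the joint square function of $W_k$ and $f$, whose trace can only decrease under the semigroup. A second ingredient is a matrix-valued holomorphic calculus on BMO, which takes the place of Calder\'on-Zygmund theory.


\subsection{Noncommutative $L_p$-spaces.}


We fix a von Neumann algebra $\M$ with a normal semifinite faithful trace $\tau$, and write $L_p=L_p(\M)$; see \cite{PX03}. For a separable Hilbert space $K$, let $L_p(\M;K^c)$ be the column subspace of $L_p(B(K)\overline\otimes\M)$. In an orthonormal basis its elements are columns $x=(x_i)$, with
 $$|x|^2=\sum_i|x_i|^2,\qquad \|x\|_p=\big\||x|\big\|_p .$$
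For $p<\8$, a column belongs to this space as soon as its finite sections are bounded, and they then converge to it. Operators on $K$ act on columns from the left, and $\M$ acts from the right. The column spaces form a complex interpolation scale, and $L_2(\M;K^c)$ is the Hilbert space $K\otimes L_2$. We will use the usual factorization property: for $y\in L_p^+$,
 \begin{equation}\label{douglas}
 |x|^2\le y^2\quad\Longrightarrow\quad x=cy\;\text{ for a column $c$ with }\|c\|_\8\le1 .
 \end{equation}

The symbols $\les$ and $\approx$ denote inequality and equivalence up to absolute constants. Any dependence on a parameter is shown by a subscript.


\subsection{Markov semigroups.}


A \emph{Markov semigroup} is a weak* continuous semigroup $T_u=e^{-uA}$, $u\ge0$, of normal unital completely positive maps on $\M$ such that $\tau(xT_uy)=\tau(yT_ux)$ for $x,y\in L_1\cap\M$. It preserves $\tau$ and satisfies the Kadison-Schwarz inequality $|T_ux|^2\le T_u|x|^2$. It acts by contractions on every $L_p(\M;K^c)$, strongly continuously if $p<\8$. The subordinated Poisson semigroup is the Markov semigroup
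 $$P_t=e^{-t\sqrt A}=\int_0^\8\kappa_t(u)T_u\,du,\qquad \kappa_t(u)=\frac{t}{2\sqrt\pi}\,u^{-\frac32}e^{-\frac{t^2}{4u}} .$$
Since $\kappa_t(u)/t$ decreases in $t$,
 \begin{equation}\label{harnack}
 P_rx\le 2P_tx\quad\text{for } x\ge0 \text{ and } t\le r\le 2t .
 \end{equation}
For $p<\8$, let $L_p^0$ be the closed subspace of those $f\in L_p$ with $\|P_tf\|_p\to0$ as $t\to\8$.

All angles below lie in $(\frac\pi2,\pi)$. Let $\Sigma_\theta=\{z\neq0:|\arg z|<\theta\}$. The algebra $H_0^\8(\Sigma_\theta)$ consists of the holomorphic functions on $\Sigma_\theta$ that are $O(\min(|z|^\delta,|z|^{-\delta}))$ for some $\delta>0$, and $\|\ \|_\theta$ denotes the supremum norm on $\Sigma_\theta$. By Cauchy's formula on $\partial\Sigma_\omega$, $\omega<\theta$, each $\f\in H_0^\8(\Sigma_\theta)$ is the Laplace transform of an integrable function $k$. We put $\f(A)=\int_0^\8k(u)T_u\,du$. The same formula gives, on every $L_p(\M;K^c)$,
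 \begin{equation}\label{cauchy}
 \|\f(A)\|\le\|k\|_1\les_\omega\int_{\partial\Sigma_\omega}|\f(z)|\,\Big|\frac{dz}z\Big| .
 \end{equation}
This calculus is defined and multiplicative for all Laplace transforms of finite measures (see \cite{Haase}). The bound \eqref{cauchy} also holds for matrix-valued $\f$ acting on finite columns, with the operator norm of $\f(z)$ on the right. It shows that $\|P_t\f(A)\|\to0$ as $t\to\8$, so $\f(A)$ maps $L_p$ into $L_p^0$. Finally, with $\f^\sharp(z)=\overline{\f(\bar z)}$,
 \begin{equation}\label{adjoint}
 \tau\big(g^*\f(A)f\big)=\tau\big((\f^\sharp(A)g)^*f\big),\qquad f\in L_1,\ g\in\M .
 \end{equation}


\subsection{Hardy and BMO spaces.}


Let $H=L_2((0,\8),\frac{dr}r)$. Fix an orthonormal basis $(e_i)$ of $H$ made of bounded real functions, each supported in an interval $[2^j,2^{j+1}]$. For $\f\in H_0^\8(\Sigma_\theta)$ and $f\in L_p$, the square function
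 $$s^c_\f(f)=\Big(\int_0^\8|\f(r^2A)f|^2\,\frac{dr}r\Big)^{\frac12}$$
is the modulus of $r\mapsto\f(r^2A)f$, regarded as an element of $L_p(\M;H^c)$. The coordinates of this column are $\f_i(A)f$, where
 \begin{equation}\label{coordinates}
 \f_i(z)=\int_0^\8\f(r^2z)e_i(r)\,\frac{dr}r .
 \end{equation}
We set $\|s^c_\f(f)\|_p=\8$ if the column is not in $L_p(\M;H^c)$. Thus $\|s^c_\f(\cdot)\|_p$ is lower semicontinuous on $L_p$.

For $\f(z)=\sqrt z\,e^{-\sqrt z}$ we write $s^c=s^c_\f$ and $Q_r=\f(r^2A)=-r\partial_rP_r$. For $1\le p\le2$ the column Hardy space is
 $$\Ha_p^c=\big\{f\in L_p^0:\ \|f\|_{\Ha_p^c}=\|s^c(f)\|_p<\8\big\}.$$
By the spectral theorem, $\Ha_2^c=L_2^0$ and $\|f\|_{\Ha_2^c}=\frac12\|f\|_2$.

Let $\Omega$ be the set of pairs $(t,\nu)$ with $t>0$, $\nu\in L_1^+$ and $\tau(\nu)\le1$. For $g\in\M$ put
 \begin{equation}\label{bmo}
 \|g\|_{\BMO^c}=\sup_{t>0}\big\|P_t|g-P_tg|^2\big\|_\8^{\frac12}.
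 \end{equation}
This is the norm of $Jg=\big((g-P_tg)(P_t\nu)^{\frac12}\big)_{(t,\nu)}$ in $\ell_\8(\Omega;L_2)$. For an infinite trace, BMO has to be defined by a weak completion (compare \cite{JM}). We let $\BMO^c$ be the weak* closure of $J(\M)$ in $\ell_\8(\Omega;L_2)$. For a finite trace, Theorem~\ref{duality} gives a concrete description.

An \emph{atom} is an element of $L_1$ of the form
 $$(1-P_t)\big(b\,(P_t\nu)^{\frac12}\big),\qquad (t,\nu)\in\Omega,\quad\|b\|_2\le1 .$$
The space $\Hat$ consists of the sums $\sum_j\lambda_ja_j$ with atoms $a_j$ and $\sum_j|\lambda_j|<\8$, normed by the infimum of $\sum_j|\lambda_j|$. Lastly, for $f\in L_1$ let
 $$\|f\|_*=\sup\big\{|\tau(g^*f)|:\ g\in\M,\ \|g\|_{\BMO^c}\le1\big\}\in[0,\8].$$
Since $\|g\|_{\BMO^c}\le2\|g\|_\8$, we have $\|f\|_1\le2\|f\|_*$.


\subsection{Main results.}


In the three theorems below, $(T_u)$ is an arbitrary Markov semigroup. The row versions follow by taking adjoints.

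\begin{thm}\label{duality}
The following assertions hold with absolute constants.
\begin{enumerate}[\rm i)]
\item $\|s^c(f)\|_1\approx\|f\|_*$ for every $f\in L_1^0$.
\item $\Ha_1^c=\Hat$, and the dual of this Banach space is $\BMO^c$.
\item Let $\tau$ be finite. Then $L_2^0$ is dense in $\Ha_1^c$. The bounded functionals on $\Ha_1^c$ are exactly the extensions of $f\mapsto\tau(g^*f)$, where $g\in L_2^0$ and \eqref{bmo} is finite. The norm of the functional is equivalent to \eqref{bmo}.
\end{enumerate}
\end{thm}

The same construction of weights shows that $\Ha_1^c$ is the correct endpoint of the scale $\Ha_p^c$.

\begin{thm}\label{interpolation}
Let $1<p<2$ and $\eta=\frac2p-1$. Then $(\Ha_2^c,\Ha_1^c)_\eta=\Ha_p^c$ for the complex method, with absolute constants. Moreover, there is an absolute constant $C$ such that
 \begin{equation}\label{reverse}
 \|f\|_p\le C\,\|s^c(f)\|_p,\qquad 1\le p\le2,\quad f\in L_p^0 .
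 \end{equation}
\end{thm}

The last theorem is the semigroup counterpart of the main result of \cite{XXX}.

\begin{thm}\label{test}
Let $1\le p\le2$, $\frac\pi2<\theta<\pi$ and $\f\in H_0^\8(\Sigma_\theta)$.
\begin{enumerate}[\rm i)]
\item The norm of $\f(A)$ on $\Ha_p^c$ and on $\BMO^c$ is at most $C_\theta\|\f\|_\theta$.
\item If $\f\neq0$, then $\|s^c_\f(f)\|_p\approx_\f\|s^c(f)\|_p$ for every $f\in L_p^0$.
\end{enumerate}
\end{thm}

\begin{rk}
In the commutative case the theorems cover all stochastically complete Riemannian manifolds and all conservative reversible Markov chains in continuous time. For the Poisson semigroups of the Laplacian and of the Ornstein-Uhlenbeck operator on $\real^d$, they give Fefferman's duality with constants independent of $d$.
\end{rk}

\begin{rk}
The BMO part of Theorem~\ref{test} i) was proved by Ferguson, Mei and Simanek \cite{FMS} under the assumption $\Gamma_2\ge0$. The best constant in \eqref{reverse} was investigated by Xu \cite{Xu}. The usual proof by $L_p$ duality gives a bound that blows up as $p\to1$. For the classical Poisson semigroup, the sharp behavior as $p\to1$ is due to Hong, Xu and Zhang \cite{HXZ}; see \cite{LLL} for a recent account. By \eqref{reverse}, the constant stays bounded for every Markov semigroup.
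\end{rk}

Section~\ref{calculus} establishes the functional calculus on BMO and the upper bound for square functions. Section~\ref{carleson} treats Carleson measures. The three theorems are proved in Sections~\ref{proof1}, \ref{proof2} and \ref{proof3}. Section~\ref{heat} examines what happens without subordination, and Section~\ref{free} deals with free groups.


\section{Functional calculus and square functions}
\label{calculus}


In this section $g$ is a finite column with entries in $\M$, and $\|g\|_{\BMO^c}$ is still defined by \eqref{bmo}. Replacing $A$ by $t^2A$ does not change this seminorm, so an estimate at scale $t$ need only be proved for $t=1$. It will be convenient to average with the resolvent. Put
 $$R_t=(1+t^2A)^{-1}=\int_0^\8e^{-u}\,T_{t^2u}\,du,\qquad N_t(g)=\big\|R_t|g|^2\big\|_\8^{\frac12}.$$
Then $N_t$ is a seminorm and $N_t(g)\le\|g\|_\8$.

\begin{lem}\label{elementary}
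\begin{enumerate}[\rm i)]
\item $\|P_tg\|_{\BMO^c}\le\|g\|_{\BMO^c}$ and $\|(P_t-P_{2t})g\|_\8\le\|g\|_{\BMO^c}$.
\item $\|g\|_{\BMO^c}\approx\sup_{t>0}N_t(g-P_tg)$.
\item If $\f$ is a matrix with entries in $H_0^\8(\Sigma_\theta)$ and $\omega<\theta$, then
 $$\|\f(A)g\|_\8\les_\omega\|g\|_{\BMO^c}\int_{\partial\Sigma_\omega}\|\f(z)\|\,\Big|\frac{dz}z\Big| .$$
\end{enumerate}
\end{lem}

\begin{proof}
Both inequalities in i) follow from the Kadison-Schwarz inequality.

For $x\in\M_+$ let $\mu(x)=\|\int_0^1T_ux\,du\|_\8$. Then $\|\int_n^{n+1}T_ux\,du\|_\8\le\mu(x)$ for all $n\ge0$. Cutting the integrals that define $P_1$ and $R_1$ into unit intervals, we get
 \begin{equation}\label{mu}
 \|P_1x\|_\8\les\mu(x)\approx\|R_1x\|_\8 .
 \end{equation}
This is one half of ii). For the other, note that $\kappa_t(u)\gtrsim t^{-2}$ when $t^2/4\le u\le t^2$. Hence
 $$\mu(x)\les\sum_{j\ge0}4^{-j}\|P_{2^{-j}}x\|_\8 .$$
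Take $x=|g-P_1g|^2$. By the triangle inequality and i),
 $$\|P_{2^{-j}}x\|_\8^{\frac12}\le\|g\|_{\BMO^c}+\|(P_{2^{-j}}-P_1)g\|_\8\le(1+j)\|g\|_{\BMO^c}.$$
Summing over $j$ gives ii).

For iii), let $\psi_t(z)=e^{-t\sqrt z}-e^{-2t\sqrt z}$. The integral $c=\int_0^\8\psi_t(z)^2\frac{dt}t$ is a positive constant for $z>0$, hence for all $z\in\Sigma_\theta$. Moreover, $\int_0^\8|\psi_t(z)|\frac{dt}t\les_\omega1$ on $\partial\Sigma_\omega$. By \eqref{cauchy} and Fubini's theorem,
 $$\f(A)g=\frac1c\int_0^\8(\f\psi_t)(A)\,(P_t-P_{2t})g\,\frac{dt}t$$
and
 $$\int_0^\8\|(\f\psi_t)(A)\|\,\frac{dt}t\les_\omega\int_{\partial\Sigma_\omega}\|\f(z)\|\,\Big|\frac{dz}z\Big| .$$
We conclude by i).
\end{proof}

\begin{prop}\label{bmo calculus}
Let $m$ be a finite rectangular matrix with entries in $H_0^\8(\Sigma_\theta)$, and let $\|m\|_\theta$ be the supremum of its operator norm on $\Sigma_\theta$. Then
 $$\|m(A)g\|_{\BMO^c}\les_\theta\|m\|_\theta\,\|g\|_{\BMO^c}.$$
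\end{prop}

\begin{proof}
Assume $\|m\|_\theta=1$. Let $m$ be the Laplace transform of $k$, so that $m(A+1)=\int_0^\8k(u)e^{-u}T_u\,du$. We first show that
 \begin{equation}\label{local}
 N_1\big(m(A+1)x\big)\le N_1(x)
 \end{equation}
for every column $x$ of the appropriate length. Let $\nu\in L_1^+$ and $w=R_1\nu$. Then
 $$T_uw=e^u\int_u^\8e^{-v}T_v\nu\,dv\le e^uw .$$
Let $K_w$ be the Hilbert space obtained from $\M$ with the seminorm $\|y\|_w=\tau(w|y|^2)^{1/2}$. By the Kadison-Schwarz inequality,
 $$\|T_uy\|_w^2\le\tau\big((T_uw)|y|^2\big)\le e^u\|y\|_w^2 .$$
So $e^{-u}T_u$ induces a semigroup of contractions on $K_w$. It is weakly, hence strongly, continuous. By the theorem of Sz.-Nagy \cite{SNF}, it is the compression of a strongly continuous unitary group. The spectral theorem for this group shows that $m(A+1)$, acting on columns over $K_w$, has norm at most $\sup_{\xi\in\real}\|m({\rm i}\xi)\|\le1$. Since $\|x\|_w^2=\tau(\nu R_1|x|^2)$, the supremum over $\tau(\nu)\le1$ gives \eqref{local}.

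Now write
 $$(1-P_1)m(A)g=m(A+1)(g-P_1g)+\f(A)g,$$
where $\f(z)=\big(m(z)-m(z+1)\big)(1-e^{-\sqrt z})$. Fix $\omega<\theta'<\theta$. For $z\in\Sigma_{\theta'}$, the segment $[z,z+1]$ lies in $\Sigma_{\theta'}$, at distance at least $|z|\sin\theta'$ from the origin. Cauchy's estimate for $m'$ therefore gives $\|m(z)-m(z+1)\|\les_\theta\min(1,|z|^{-1})$. Consequently,
 $$\|\f(z)\|\les_\theta\min\big(|z|^{\frac12},|z|^{-1}\big),\qquad z\in\Sigma_{\theta'} .$$
By \eqref{local} and Lemma~\ref{elementary} ii), iii),
 $$N_1\big((1-P_1)m(A)g\big)\le N_1(g-P_1g)+\|\f(A)g\|_\8\les_\theta\|g\|_{\BMO^c}.$$
The same bound holds at every scale, because $\|m\|_\theta$ is invariant under dilations. Lemma~\ref{elementary} ii) completes the proof.
\end{proof}

When $m$ is a row, the proposition yields upper bounds for square functions. Put
 $$[\f]_\theta=\sup_{z\in\Sigma_\theta}\Big(\int_0^\8|\f(r^2z)|^2\,\frac{dr}r\Big)^{\frac12}.$$

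\begin{cor}\label{upper}
For $\f\in H_0^\8(\Sigma_\theta)$ and $f\in L_1$,
 $$\|\f(A)f\|_*\les_\theta\|\f\|_\theta\|f\|_*\quad\text{and}\quad\|s^c_\f(f)\|_1\les_\theta[\f]_\theta\|f\|_* .$$
In particular, $\|s^c(f)\|_1\les\|f\|_*$.
\end{cor}

\begin{proof}
The first inequality follows from \eqref{adjoint} and Proposition~\ref{bmo calculus}. For the second, let $y=(y_i)_{i\le n}$ be a column with $\|y\|_\8\le1$, and let $\f_i$ be as in \eqref{coordinates}. The row $m=(\f_i^\sharp)_{i\le n}$ satisfies $\|m\|_\theta\le[\f]_\theta$ by Bessel's inequality. Hence
 $$\Big|\sum_{i\le n}\tau\big(y_i^*\f_i(A)f\big)\Big|=\big|\tau\big((m(A)y)^*f\big)\big|\les_\theta[\f]_\theta\|f\|_* .$$
Take the supremum over $y$ and $n$.
\end{proof}


\section{Carleson measures}
\label{carleson}


When $m$ is a column, Proposition~\ref{bmo calculus} yields a Carleson condition. We use the operators
 $$\wt Q_r=r^2AP_r .$$

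\begin{lem}\label{carleson bmo}
For $g\in\M$ and $t>0$,
 $$\Big\|P_t\int_0^{8t}|\wt Q_rg|^2\,\frac{dr}r\Big\|_\8\les\|g\|_{\BMO^c}^2 .$$
\end{lem}

\begin{proof}
Let $t=1$. For each $e_i$ supported in $(0,8]$ define
 $$m_i(z)=\frac1{1-e^{-\sqrt z}}\int_0^8r^2z\,e^{-r\sqrt z}\,e_i(r)\,\frac{dr}r .$$
On $\Sigma_{3\pi/4}$ we have ${\rm Re}\sqrt z\gtrsim|z|^{1/2}$, so
 $$|1-e^{-\sqrt z}|^2\gtrsim\min(|z|,1),\qquad\int_0^8\big|r^2z\,e^{-r\sqrt z}\big|^2\,\frac{dr}r\les\min(|z|^2,1).$$
Thus $m_i\in H_0^\8(\Sigma_{3\pi/4})$ and $\sum_i|m_i|^2\les1$ on this sector. The elements $(1-P_1)m_i(A)g$ are the coordinates of $r\mapsto\wt Q_rg$ on $(0,8]$. Apply Proposition~\ref{bmo calculus} to the finite sections of the column $(m_i)$, and pass to the increasing limit.
\end{proof}

We next describe the weights that can be integrated against these measures. For $k\in\mathbb Z$ and $n\ge1$ let
 $$t_k=2^{-k-2},\qquad I_k=(4t_k,8t_k],\qquad E_n=(2^{-n},2^n]=\bigcup_{-n<k\le n}I_k .$$
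A \emph{weight on $E_n$} is a function $W:E_n\to L_1^+$ with a constant value $W_k$ on each $I_k$. It has \emph{mass at most $M$} if there are $\Delta_j\in L_1^+$ such that
 $$W_k\le\sum_{-n<j\le k}P_{t_j}\Delta_j\quad(-n<k\le n)\qquad\text{and}\qquad\sum_j\tau(\Delta_j)\le M .$$
For $b:E_n\to L_2$ we write $\|b\|_2^2=\int_{E_n}\|b(r)\|_2^2\frac{dr}r$.

\begin{lem}\label{synthesis}
If $W$ is a weight on $E_n$ of mass at most $M$, then
 $$\Big\|\int_{E_n}\wt Q_r\big(b(r)W(r)^{\frac12}\big)\,\frac{dr}r\Big\|_*\les M^{\frac12}\|b\|_2 .$$
\end{lem}

\begin{proof}
Let $h$ denote the integral, and let $g\in\M$. By \eqref{adjoint} and the Cauchy-Schwarz inequality,
 $$|\tau(g^*h)|^2\le\|b\|_2^2\int_{E_n}\tau\big(W(r)|\wt Q_rg|^2\big)\,\frac{dr}r .$$
Since $I_k\subset(0,8t_j]$ for $k\ge j$, the last integral is at most
 $$\sum_j\tau\Big(\Delta_j\,P_{t_j}\int_0^{8t_j}|\wt Q_rg|^2\,\frac{dr}r\Big).$$
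By Lemma~\ref{carleson bmo}, this is $\les M\|g\|^2_{\BMO^c}$.
\end{proof}


\section{Proof of Theorem \ref{duality}}
\label{proof1}


In view of Lemma~\ref{synthesis}, our task is to factor $Q_rf$ through a weight of controlled mass. We do this for all
 $$1\le p<2,\qquad\beta=\frac1p-\frac12,$$
since the case $p>1$ will be needed in the next section. For $W\in L_1^+$ and $x\in L_p(\M;K^c)$ put
 $$\Phi(W,x)=\tau\Big[\big(W^{\frac2p}+|x|^2\big)^{\frac p2}\Big]=\big\|(W^{\frac1p},x)\big\|_p^p ,$$
where $(W^{1/p},x)$ is read as a column.

\begin{lem}\label{monotone}
Let $P=P_t$, let $W,Z\in L_1^+$ and let $x\in L_p(\M;K^c)$.
\begin{enumerate}[\rm i)]
\item If $x=bZ^\beta$ with $b\in L_2(\M;K^c)$, then $Px=b'(PZ)^\beta$ with $\|b'\|_2\le\|b\|_2$.
\item $\Phi(PW,Px)\le\Phi(W,x)$.
\end{enumerate}
\end{lem}

\begin{proof}
i) It suffices to treat one coordinate. Since $0<2\beta\le1$, the operator Jensen inequality gives $P(Z^{2\beta})\le(PZ)^{2\beta}$. For $y\in L_1\cap\M$ we therefore have
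 \begin{align*}
 |\tau(y^*Px)|&\le\|b\|_2\,\|(Py)Z^\beta\|_2\le\|b\|_2\,\tau\big(P(Z^{2\beta})|y|^2\big)^{\frac12}\\
 &\le\|b\|_2\,\|y(PZ)^\beta\|_2 .
 \end{align*}
The Riesz representation theorem provides $b'$.

ii) For $p=1$ this is just the contractivity of $P$ on columns in $L_1$. For $p>1$ we use Uhlmann's monotonicity theorem \cite{Uhlmann} (see also \cite{Petz}), which in our setting states that
 \begin{equation}\label{uhlmann}
 \big\|W^{\frac12-\beta}(Py)Z^\beta\big\|_2\le\big\|(PW)^{\frac12-\beta}\,y\,(PZ)^\beta\big\|_2
 \end{equation}
for all $y\in\M$, $W,Z\in L_1^+$ and $0<\beta<\frac12$.

Take $Z=(W^{2/p}+|x|^2)^{p/2}$. By \eqref{douglas}, $(W^{1/p},x)=cZ^{1/p}$ with $\|c\|_\8\le1$. Setting $(b_0,b)=cZ^{1/2}$, we get
 \begin{equation}\label{split}
 W^{\frac1p}=b_0Z^\beta,\qquad x=bZ^\beta,\qquad\|b_0\|_2^2+\|b\|_2^2\le\tau(Z).
 \end{equation}
In particular, $W=W^{\frac12-\beta}b_0Z^\beta$. So \eqref{uhlmann} gives
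 $$|\tau(y^*PW)|=|\tau((Py)^*W)|\le\|b_0\|_2\,\big\|(PW)^{\frac12-\beta}\,y\,(PZ)^\beta\big\|_2,\qquad y\in\M .$$
Hence $PW=(PW)^{\frac12-\beta}b_0'(PZ)^\beta$ for some $b_0'$ with $\|b_0'\|_2\le\|b_0\|_2$. We may assume that the left support of $b_0'$ lies under the support of $PW$. Cancelling the first factor, we obtain $(PW)^{1/p}=b_0'(PZ)^\beta$. With $b'$ given by i), H\"older's inequality yields
 $$\big\|((PW)^{\frac1p},Px)\big\|_p\le\|(b_0',b')\|_2\,\tau(PZ)^\beta\le\tau(Z)^{\frac1p}.\qedhere$$
\end{proof}

The next lemma describes the effect of adding one term to a square function. Its second part is the telescoping estimate of \cite[Lemmas~4.1 and 5.1]{XXX}, written as a factorization.

\begin{lem}\label{increment}
Let $D\in L_{p/2}^+$.
\begin{enumerate}[\rm i)]
\item If $X\ge Y$ in $L_{p/2}^+$, then
 $$\tau\big[(X+D)^{\frac p2}\big]-\tau\big[X^{\frac p2}\big]\le\tau\big[(Y+D)^{\frac p2}\big]-\tau\big[Y^{\frac p2}\big].$$
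\item Let $W\in L_1^+$ and $Z=(W^{2/p}+D)^{p/2}$. Then $Z\ge W$. Every column $x$ with $|x|^2\le D$ can be written as $x=bZ^\beta$ with $\|b\|_2^2\le2\tau(Z-W)$.
\end{enumerate}
\end{lem}

\begin{proof}
i) By approximation in $L_{p/2}$, we may assume that $X,Y,D$ belong to a corner $e\M e$ with $\tau(e)<\8$, and that $Y$ is invertible there. The left side is then
 $$\frac p2\int_0^1\tau\big[(X+uD)^{\frac p2-1}D\big]\,du .$$
The right side has the same form, and $\lambda\mapsto\lambda^{\frac p2-1}$ is operator decreasing.

ii) The inequality $Z\ge W$ holds because $\lambda\mapsto\lambda^{p/2}$ is operator monotone. We may assume $Z\neq0$. Since $W^{2/p}+|x|^2\le Z^{2/p}$, we again have a factorization \eqref{split}. H\"older's inequality gives $\tau(W)^{1/p}\le\|b_0\|_2\,\tau(Z)^\beta$. With $\rho=\tau(W)/\tau(Z)\le1$, this reads $\|b_0\|_2^2\ge\rho^{2/p}\tau(Z)$. Therefore
 $$\|b\|_2^2\le\big(1-\rho^{\frac2p}\big)\tau(Z)\le2(1-\rho)\tau(Z).\qedhere$$
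\end{proof}

We truncate the square function by applying the semigroup to it as a Hilbert space-valued function, a device of Fefferman and Stein \cite{FS}. Let $f\in\Ha_p^c$, and let $U\in L_p(\M;H^c)$ be the column $U(r)=Q_rf$. Then
 \begin{equation}\label{shift}
 (P_tU)(r)=\frac r{r+t}\,U(r+t).
 \end{equation}
In other words, $P_tU=v_tU$, where $v_t$ is the operator on $H$ given by $v_th(r)=\frac r{r+t}h(r+t)$. A change of variable shows that $v_t^*v_t$ is the multiplication by $(1-t/r)_+$. Thus
 \begin{equation}\label{truncated}
 |P_tU|^2=U^*v_t^*v_tU=\int_0^\8\Big(1-\frac tr\Big)_+|Q_rf|^2\,\frac{dr}r .
 \end{equation}
Moreover, the contractions $v_t$ tend strongly to $0$ as $t\to\8$. By the density of finite columns,
 \begin{equation}\label{vanish}
 \lim_{t\to\8}\|P_tU\|_p=0 .
 \end{equation}

The following proposition is the main step of the paper.

\begin{prop}\label{weight}
Let $f\in\Ha_p^c$ and $n\ge1$. There are a weight $W$ on $E_n$, of mass at most $8\|f\|^p_{\Ha_p^c}$, and a function $b:E_n\to L_2$ such that
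 $$Q_rf=b(r)W(r)^\beta\;\text{ for a.e. }r\in E_n\qquad\text{and}\qquad\|b\|_2^2\les\|f\|^p_{\Ha_p^c}.$$
\end{prop}

\begin{proof}
For $k\in\mathbb Z$ put
 $$U_k=P_{t_k}U,\qquad S_k=|U_k|^2,\qquad D_k=S_k-S_{k-1},\qquad\sigma_k=\tau\big(S_k^{\frac p2}\big).$$
By \eqref{truncated}, $D_k\ge0$ and $\sigma_{k-1}\le\sigma_k\le\|f\|_{\Ha_p^c}^p$. Since $t_{k-1}=2t_k$, we also have
 \begin{equation}\label{covariance}
 P_{t_k}U_k=U_{k-1}.
 \end{equation}
Starting from $W_{-n}=0$, define for $-n<k\le n$
 $$Z_k=\big(W_{k-1}^{\frac2p}+D_k\big)^{\frac p2},\qquad\Delta_k=Z_k-W_{k-1},\qquad W_k=P_{t_k}Z_k .$$
By Lemma~\ref{increment} ii), $\Delta_k\ge0$. Iterating $W_k=P_{t_k}(W_{k-1}+\Delta_k)$ and using \eqref{harnack}, we find
 \begin{equation}\label{unwind}
 W_k=\sum_{-n<j\le k}P_{t_j+\cdots+t_k}\Delta_j\le\sum_{-n<j\le k}P_{t_j}(2\Delta_j).
 \end{equation}
The equality also shows that $\sum_j\tau(\Delta_j)=\tau(W_n)$.

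To estimate this trace, consider
 $$\Phi_k=\Phi(W_k,U_{k-1})=\tau\Big[\big(W_k^{\frac2p}+S_{k-1}\big)^{\frac p2}\Big].$$
By \eqref{covariance} and Lemma~\ref{monotone} ii),
 $$\Phi_k=\Phi(P_{t_k}Z_k,P_{t_k}U_k)\le\Phi(Z_k,U_k)=\tau\Big[\big(W_{k-1}^{\frac2p}+D_k+S_k\big)^{\frac p2}\Big].$$
Let $D=S_k-S_{k-2}$. Then $D_k+S_k\le S_{k-2}+2D$. We apply Lemma~\ref{increment} i) twice with $Y=S_{k-2}$, first to $X=W_{k-1}^{2/p}+S_{k-2}$ and then to $X+D$. This gives
 $$\Phi_k\le\Phi_{k-1}+2(\sigma_k-\sigma_{k-2}).$$
Since $\Phi_{-n}=\sigma_{-n-1}$, summation over $k$ yields
 \begin{equation}\label{mass}
 \sum_j\tau(\Delta_j)=\tau(W_n)\le\Phi_n\le2(\sigma_n+\sigma_{n-1})\le4\|f\|^p_{\Ha_p^c}.
 \end{equation}
Together with \eqref{unwind}, this is the required bound on the mass.

It remains to construct $b$. Let $I_k'=(3t_k,7t_k]$. The nonnegative function $(1-t_k/r)_+-(1-2t_k/r)_+$ is at least $\frac17$ on $I_k'$. So \eqref{truncated} gives $|\mathbf 1_{I_k'}U|^2\le7D_k$. By Lemma~\ref{increment} ii),
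 $$\mathbf 1_{I_k'}U=b_kZ_k^\beta\quad\text{with}\quad\|b_k\|_2^2\le14\,\tau(\Delta_k).$$
Apply $P_{t_k}$. By Lemma~\ref{monotone} i) and \eqref{shift}, there is $b_k'$ with $\|b_k'\|_2\le\|b_k\|_2$ such that
 $$\frac r{r+t_k}\,Q_{r+t_k}f=b_k'(r)W_k^\beta\quad\text{for a.e. }r\in I_k' .$$
As $I_k=I_k'+t_k$, we can define $b$ on $I_k$ by $b(r+t_k)=\frac{r+t_k}r\,b_k'(r)$. Then $Q_rf=b(r)W_k^\beta$ a.e. on $I_k$, and
 $$\int_{I_k}\|b(r)\|_2^2\,\frac{dr}r\le\frac43\|b_k'\|_2^2\le19\,\tau(\Delta_k).$$
Summing over $k$ and using \eqref{mass} finishes the proof.
\end{proof}

The truncation to $E_n$ will be removed by means of the operators
 $$\Pi_n=P_{2^{-n}}-P_{2^n},\qquad\Lambda_n=4\int_{E_n}\wt Q_rQ_r\,\frac{dr}r .$$

\begin{lem}\label{approximation}
Let $(\Theta_n)$ be either $(\Pi_n)$ or $(\Lambda_n)$.
\begin{enumerate}[\rm i)]
\item For $f\in\Ha_p^c$, we have $\Theta_nf\to f$ both in $L_p$ and in $\Ha_p^c$.
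\item Let $X$ be a Banach space continuously included in $L_p$. Suppose that $\|\Theta_nf\|_X\le C\|f\|_{\Ha_p^c}$ for all $n$ and all $f\in\Ha_p^c$. Then $\Ha_p^c\subset X$ and $\|f\|_X\le2C\|f\|_{\Ha_p^c}$.
\end{enumerate}
\end{lem}

\begin{proof}
i) Let $x\in L_p(\M;K^c)$ satisfy $P_tx\to0$ as $t\to\8$. Clearly $\Pi_nx\to x$. Next, the function $\chi(\zeta)=(1+2\zeta+2\zeta^2)e^{-2\zeta}$ has derivative $-4\zeta^2e^{-2\zeta}$. Hence
 $$\Lambda_n=\chi(2^{-n}\sqrt A)-\chi(2^n\sqrt A),\quad\text{where}\quad\chi(a\sqrt A)=P_{2a}+Q_{2a}+\tfrac12\wt Q_{2a}.$$
By \eqref{cauchy}, the $\Lambda_n$ are uniformly bounded. Their symbols are uniformly bounded on $\Sigma_{3\pi/4}$ and tend pointwise to $1$. So \eqref{cauchy} and dominated convergence give $\|\Lambda_n\Pi_j-\Pi_j\|\to0$ for each fixed $j$. It follows that $\Lambda_nx\to x$. Now take $x=f$ and, using \eqref{vanish}, $x=U$.

ii) Put $f_0=f$ and $f_{j+1}=f_j-\Theta_{n_j}f_j$. By i), we can choose $n_j$ so that the norms of $f_{j+1}$ in $L_p$ and in $\Ha_p^c$ are at most half those of $f_j$. The series $\sum_j\Theta_{n_j}f_j$ then converges to $f$ in $L_p$, and the sum of the $X$-norms of its terms is at most $2C\|f\|_{\Ha_p^c}$.
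\end{proof}

\begin{proof}[Proof of Theorem~\ref{duality}]
We use the preceding results with $p=1$ and $\beta=\frac12$.

i) One inequality is in Corollary~\ref{upper}. For the other, let $f\in\Ha_1^c$. Proposition~\ref{weight} and Lemma~\ref{synthesis} give $\|\Lambda_nf\|_*\les\|f\|_{\Ha_1^c}$. Since $\Lambda_nf\to f$ in $L_1$, we obtain $\|f\|_*\les\|f\|_{\Ha_1^c}$.

ii) Define $J_*:\ell_1(\Omega;L_2)\to L_1$ by
 $$J_*b=\sum_{(t,\nu)\in\Omega}(1-P_t)\big(b_{t,\nu}(P_t\nu)^{\frac12}\big).$$
This map is bounded, and $\Hat$ is its range with the quotient norm. For $g\in\M$ we have $\langle b,Jg\rangle=\tau(g^*J_*b)$. So the preannihilator of $J(\M)$ is $\ker J_*$. Thus $\Hat$ is a Banach space whose dual is $\BMO^c$, under a sesquilinear pairing. The same identity shows that
 \begin{equation}\label{norming}
 \|g\|_{\BMO^c}=\sup\big\{|\tau(g^*a)|:\ a\text{ an atom}\big\},\qquad g\in\M .
 \end{equation}
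We are left with proving $\Hat=\Ha_1^c$.

The operator $P_r(1-P_t)=\int_r^{r+t}Q_\rho\frac{d\rho}\rho$ tends to $0$ in norm as $r\to\8$. Hence $\Hat\subset L_1^0$. By \eqref{norming}, $\|f\|_*\le\|f\|_{\Hat}$. So i) gives $\Hat\subset\Ha_1^c$.

For the converse we use Lemma~\ref{monotone} i) twice. First,
 $$P_r\big(b(P_t\nu)^{\frac12}\big)=b'(P_tP_r\nu)^{\frac12}\quad\text{with }\|b'\|_2\le\|b\|_2,$$
so $P_r$ maps atoms to atoms. Thus $\Pi_n$ has norm at most $2$ on $\Hat$. Second, if $\|f\|_1\le1$, the polar decomposition gives $f=b|f|^{1/2}$ with $\|b\|_2\le1$. Then
 $$(P_t-P_{2t})f=(1-P_t)\big(b'(P_t|f|)^{\frac12}\big)$$
is an atom. Hence $\Pi_n$ is bounded from $L_1$ to $\Hat$.

Let $\ell$ be a functional of norm one on $\Hat$. Then $\ell\circ\Pi_n$ is bounded on $L_1$, so it equals $\tau(g^*\,\cdot)$ for some $g\in\M$. By \eqref{norming}, $\|g\|_{\BMO^c}\le2$. Taking the supremum over $\ell$, we find for $f\in\Ha_1^c$
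 $$\|\Pi_nf\|_{\Hat}\le2\|f\|_*\les\|f\|_{\Ha_1^c}.$$
Lemma~\ref{approximation} ii) now gives $\Ha_1^c\subset\Hat$.

iii) Let $\tau$ be finite. Then $L_2^0\subset\Ha_1^c$ continuously. This inclusion has dense range: indeed $\Pi_nf\to f$ in $\Ha_1^c$, the map $\Pi_n:L_1\to\Ha_1^c$ is bounded, and $\Pi_n(\M)\subset L_2^0$. So a functional $\ell$ on $\Ha_1^c$ is determined by a unique $g\in L_2^0$. The atoms with bounded $\nu$ lie in $L_2^0$. Testing $\ell$ on them gives
 $$\tau\big(\nu P_t|g-P_tg|^2\big)\les\|\ell\|^2\,\tau(\nu),\qquad\nu\in\M_+,$$
that is, $\|g\|_{\BMO^c}\les\|\ell\|$.

Conversely, let $g\in L_2^0$ and suppose that \eqref{bmo} is finite. The Kadison-Schwarz inequality extends to $L_2$, so Lemma~\ref{elementary} i) holds for $g$. It shows that $\Pi_ng\in\M$ and $\|\Pi_ng\|_{\BMO^c}\le2\|g\|_{\BMO^c}$. Since $\Pi_ng\to g$ in $L_2$, part i) gives $|\tau(g^*f)|\les\|g\|_{\BMO^c}\|f\|_{\Ha_1^c}$ for all $f\in L_2^0$.
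\end{proof}


\section{Proof of Theorem \ref{interpolation}}
\label{proof2}


Let $X=(\Ha_2^c,\Ha_1^c)_\eta$; we refer to \cite{BL} for the complex method. For $j=1,2$, the inclusion $\Ha_j^c\subset L_j$ is bounded by an absolute constant. For $j=1$ this follows from Theorem~\ref{duality} i) and $\|f\|_1\le2\|f\|_*$. Also, $f\mapsto(Q_rf)_r$ is an isometry from $\Ha_j^c$ into $L_j(\M;H^c)$. By interpolation,
 \begin{equation}\label{easy}
 \|f\|_p\les\|f\|_X\quad\text{and}\quad\|s^c(f)\|_p\le\|f\|_X,\qquad f\in X .
 \end{equation}
The subspace $\Ha_1^c\cap\Ha_2^c$ is dense in $X$ and contained in $L_p^0$. Hence $X\subset\Ha_p^c$.

Conversely, let $\|f\|_{\Ha_p^c}\le1$, and take $W$ and $b$ from Proposition~\ref{weight}. Consider the map
 $$Vx=4\int_{E_n}\wt Q_r\,x(r)\,\frac{dr}r .$$
By the spectral theorem, $V$ is bounded from $L_2(E_n,\frac{dr}r;L_2)$ to $\Ha_2^c$, with an absolute constant. By Lemma~\ref{elementary} iii), $\|\wt Q_ry\|_*\les\|y\|_1$ for $y\in L_1$. So $V$ is also bounded from $L_2(E_n,\frac{dr}r;L_1)$ to $\Ha_1^c$, with a constant depending on $n$.

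For $0\le{\rm Re}\,z\le1$ put $h(z)=V(bW^{z/2})$, the powers being taken on the support of $W$. Splitting $W$ by its spectral projections for $(0,1]$ and $(1,\8)$, we see that $h$ is a bounded continuous function with values in $\Ha_2^c+\Ha_1^c$, holomorphic in the open strip. Its restrictions to the two boundary lines are continuous in $\Ha_2^c$ and $\Ha_1^c$, respectively. For real $y$ we have $\|bW^{{\rm i}y/2}\|_2\le\|b\|_2\les1$, so
 $$\|h({\rm i}y)\|_{\Ha_2^c}\les1 .$$
Lemma~\ref{synthesis}, applied to $bW^{{\rm i}y/2}$, and Theorem~\ref{duality} i) give
 $$\|h(1+{\rm i}y)\|_{\Ha_1^c}\les1 .$$
Both bounds are independent of $n$ and $p$. Since $\eta=2\beta$, we have $h(\eta)=\Lambda_nf$. Therefore $\|\Lambda_nf\|_X\les1$.

By Lemma~\ref{approximation} ii), $\Ha_p^c\subset X$ with an absolute constant. Inequality \eqref{reverse} now follows from \eqref{easy}, the cases $p=1$ and $p=2$ having been noted at the start. \qed


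\section{Proof of Theorem \ref{test}}
\label{proof3}


Part i) holds for $p=1$ by Corollary~\ref{upper} and Theorem~\ref{duality}, and for $p=2$ by the spectral theorem. The intermediate cases follow from Theorem~\ref{interpolation}, and the case of $\BMO^c$ follows by duality. The same argument, applied to finite sections of the square function, gives
 \begin{equation}\label{upper p}
 \|s^c_\rho(f)\|_p\le C_\omega[\rho]_\omega\,\|f\|_{\Ha_p^c},\qquad\rho\in H_0^\8(\Sigma_\omega),\quad1\le p\le2 .
 \end{equation}
This contains one half of ii). As in \cite[Lemma~4.4]{XXX}, the other half is obtained by absorbing a term that involves the Hardy norm itself. We need a version of Wiener's $L_2$ Tauberian theorem.

\begin{lem}\label{wiener}
Let $\f,\psi\in H_0^\8(\Sigma_\theta)$ with $\f\neq0$. Let $\omega<\theta$ and $\e>0$. There are finitely many $c_j\in\mathbb C$ and $a_j>0$ such that $\rho=\psi-\sum_jc_j\f(a_j\,\cdot)$ satisfies $[\rho]_\omega\le\e$.
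\end{lem}

\begin{proof}
For $\rho\in H_0^\8(\Sigma_\theta)$ let $\wh\rho(\xi)=\int_\real\rho(e^x)e^{-{\rm i}x\xi}dx$. If $|\alpha|<\theta$, a shift of contour shows that $x\mapsto\rho(e^{x+{\rm i}\alpha})$ has Fourier transform $e^{-\alpha\xi}\wh\rho(\xi)$. By Plancherel's theorem, $\wh\rho$ belongs to $K=L_2(\real,e^{2\omega|\xi|}d\xi)$ and $[\rho]_\omega\le\|\wh\rho\|_K$.

The transform of $\f(a\,\cdot)$ is $a^{{\rm i}\xi}\wh\f(\xi)$. It thus suffices to show that these functions span a dense subspace of $K$. If $h\in K$ is orthogonal to all of them, the integrable function $\bar h\,\wh\f\,e^{2\omega|\xi|}$ has zero Fourier transform. But $\wh\f$ is real analytic and not identically zero, because $\f(e^x)$ is nonzero and decays exponentially. Hence $h=0$.
\end{proof}

Fix $\omega<\theta$. Apply the lemma to $\psi(z)=\sqrt z\,e^{-\sqrt z}$ and $\e=(2C_\omega)^{-1}$. Dilating $\f$ does not change $s^c_\f$. So for $f\in\Ha_p^c$, \eqref{upper p} gives
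 $$\|s^c(f)\|_p\le\sum_j|c_j|\,\|s^c_\f(f)\|_p+\frac12\|s^c(f)\|_p .$$
Hence $\|s^c(f)\|_p\les_\f\|s^c_\f(f)\|_p$.

Finally, let $f$ be any element of $L_p^0$. The operator $\Pi_n$ is bounded from $L_p$ to $\Ha_p^c$ for $p=1$ and $p=2$, and therefore for all $1\le p\le2$. Consequently,
 $$\|s^c(\Pi_nf)\|_p\les_\f\|s^c_\f(\Pi_nf)\|_p\le2\|s^c_\f(f)\|_p .$$
Letting $n\to\8$ and using lower semicontinuity, we obtain ii). \qed


\section{Applications to heat semigroups}
\label{heat}


One can also define a BMO norm by the semigroup $(T_u)$ itself, as in \cite{JM, Mei12}:
 $$\|g\|_{\BMO^c(T)}=\sup_{u>0}\big\|T_u|g-T_ug|^2\big\|_\8^{\frac12}.$$
For semigroups that are analytic on $\M$, Theorem~\ref{duality} applies to this norm too. The first inequality below is in the spirit of the comparisons in \cite{JM}; we include its short proof.

\begin{prop}\label{analytic}
For $g\in\M$ we have $\|g\|_{\BMO^c}\les\|g\|_{\BMO^c(T)}$. If
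 \begin{equation}\label{analyticity}
 \sup_{u>0}\|uAT_u\|_{\M\to\M}\le L
 \end{equation}
for some $L\ge1$, then also $\|g\|_{\BMO^c(T)}\les_L\|g\|_{\BMO^c}$. When $\tau$ is finite, both assertions hold for $g\in L_2^0$ as well.
\end{prop}

\begin{proof}
Let $\|g\|_{\BMO^c(T)}\le1$. By the Kadison-Schwarz inequality, $\|(T_{2h}-T_h)g\|_\8\le1$ for all $h>0$. For $0<h\le u$ we have $T_{u+h}-T_u=T_{u-h}(T_{2h}-T_h)$. Hence
 $$\|(T_u-T_v)g\|_\8\le1+|\log_2(u/v)|,\qquad u,v>0 .$$
Integrating against $\kappa_1(v)\,dv$ gives $\|(T_u-P_1)g\|_\8\les1+|\log u|$. Therefore
 $$\big\|T_u|g-P_1g|^2\big\|_\8\les(1+|\log u|)^2 .$$
Integration against $\kappa_1(u)\,du$ proves the first inequality.

Now assume \eqref{analyticity}. Let $x\in\M_+$, $0<u\le1$ and $\e=(8L)^{-1}$. For $u\le v\le(1+\e)u$,
 $$\|T_vx-T_ux\|_\8\le\int_u^v\|AT_{\sigma-u/2}\|\,\|T_{u/2}x\|_\8\,d\sigma\le\frac14\|T_{u/2}x\|_\8 .$$
Averaging over $v$, we obtain, with $\mu$ as in \eqref{mu},
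 $$u\|T_ux\|_\8\le8L\,\mu(x)+\frac12\cdot\frac u2\,\|T_{u/2}x\|_\8 .$$
The supremum over $u\le1$ of the left side is finite, so the last term can be absorbed. Thus $\|T_1x\|_\8\les L\|R_1x\|_\8$.

Next, a comparison of symbols gives
 $$T_1-R_1=\Big(AT_1+2T_1-1-\int_0^1T_u\,du\Big)AR_1^2 .$$
The first factor has norm at most $L+4$. Lemma~\ref{elementary} iii) applies to both $AR_1^2$ and $R_1-P_1$. Hence $\|(T_1-P_1)g\|_\8\les L\|g\|_{\BMO^c}$. Combining the two estimates with Lemma~\ref{elementary} ii), we get
 $$\big\|T_1|g-T_1g|^2\big\|_\8^{\frac12}\les_LN_1(g-P_1g)+\|(T_1-P_1)g\|_\8\les_L\|g\|_{\BMO^c}.$$

Finally, let $\tau$ be finite and $g\in L_2^0$. Both seminorms are lower semicontinuous on $L_2$. For the first inequality, approximate $g$ in $L_2$ by $(T_{2^{-n}}-T_{2^n})g$; for the second, by $\Pi_ng$. If the right side is finite, the Kadison-Schwarz inequality shows that these approximants lie in $\M$ and that their seminorm is at most twice that of $g$.
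\end{proof}

\begin{rk}
Theorem~\ref{duality} becomes false if $P$ is replaced by $T$ in the definitions of both spaces. Let $p_u$ be the heat kernel of $\real^d$ and $f=p_1-p_2$. Then
 $$\Big|\int fg\Big|=|(T_1-T_2)g(0)|\le\|g\|_{\BMO^c(T)}.$$
On the other hand, for $n\ge2$ and $u_j=1+j/n$,
 $$\Big\|\Big(\int_0^\8|u\,\partial_uT_uf|^2\,\frac{du}u\Big)^{\frac12}\Big\|_1\gtrsim\int_1^2\|\partial_uT_uf\|_1\,du\ge\sum_{j=0}^{n-1}\|T_{u_{j+1}}f-T_{u_j}f\|_1 .$$
As $d\to\8$, Gaussian measures with different variances concentrate on disjoint shells, so the last sum tends to $4n$. The duality therefore fails for the direct sum of these semigroups over all $d$.
\end{rk}


\section{Applications to free groups}
\label{free}


Let $G$ be a discrete group, $\lambda$ its left regular representation, and $\M$ its group von Neumann algebra with the canonical trace. A conditionally negative definite function $\psi:G\to[0,\8)$ with $\psi(e)=0$ defines a Markov semigroup by $T_u\lambda(\gamma)=e^{-u\psi(\gamma)}\lambda(\gamma)$. For a finite sum $f=\sum a_\gamma\lambda(\gamma)$ supported in $\{\psi>0\}$,
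 $$s^c(f)^2=\sum_{\gamma,\gamma'}\overline{a_\gamma}\,a_{\gamma'}\,\frac{\sqrt{\psi(\gamma)\psi(\gamma')}}{\big(\sqrt{\psi(\gamma)}+\sqrt{\psi(\gamma')}\,\big)^2}\,\lambda(\gamma^{-1}\gamma').$$
Theorems~\ref{duality}, \ref{interpolation} and \ref{test} apply, with constants independent of $G$ and $\psi$.

On a free group, the word length $\psi(\gamma)=|\gamma|$ is conditionally negative definite by Haagerup's theorem \cite{Haagerup}. In this case the BMO space of the semigroup $e^{-u|\gamma|}$ itself is the dual of $\Ha_1^c$.

\begin{thm}
Let $G$ be a free group with at most countably many generators, and let $\psi$ be the word length. The dual of $\Ha_1^c$ is
 $$\Big\{g\in L_2:\ \tau(g)=0,\ \ \sup_{u>0}\big\|T_u|g-T_ug|^2\big\|_\8<\8\Big\},$$
with absolute constants. For $\f\in H_0^\8(\Sigma_\theta)$, the radial multiplier $\lambda(\gamma)\mapsto\f(|\gamma|)\lambda(\gamma)$ has norm at most $C_\theta\|\f\|_\theta$ on this space.
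\end{thm}

\begin{proof}
By a theorem of Haagerup, Steenstrup and Szwarc \cite{HSS}, for $|z|<1$ the multiplier $\lambda(\gamma)\mapsto z^{|\gamma|}\lambda(\gamma)$ has norm at most $|1-z^2|/(1-|z|^2)$ on $\M$. For $z=e^{-\zeta}$ with $|\arg\zeta|\le\frac\pi4$, this is at most $|\zeta|/{\rm Re}\,\zeta\le\sqrt2$. Cauchy's estimate then gives \eqref{analyticity} with $L=2$. Here $L_2^0$ is the space of elements of trace zero. So the assertions follow from Theorem~\ref{duality} iii), Proposition~\ref{analytic} and Theorem~\ref{test} i).
\end{proof}

The test function $ze^{-z}$ is not covered by Theorem~\ref{test}. We do not know whether it defines the same space $\Ha_1^c$ on free groups.


\end{document}
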